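\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thm-restate}
\usepackage[shortend,boxruled,linesnumbered]{algorithm2e}

\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{claim}[definition]{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\ball}{\overline{B}}
\newcommand{\OPT}{{\rm OPT}}
\newcommand{\free}{{\rm free}}
\newcommand{\sg}{{\rm sg}}
\newcommand{\slack}{{\rm sl}}
\newcommand{\val}{{\rm val}}
\newcommand{\gap}{{\rm gap}}
\newcommand{\gw}{{\rm gw}}
\newcommand{\KL}{{\rm KL}}
\newcommand{\tU}{\widetilde{U}}

\title{Online bipartite matching with delays below the logarithmic barrier}
\author{Claude}
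\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper concerns Min-cost Bipartite Perfect Matching with Delays (MBPMD). Positive and negative requests appear over time in an $n$-point metric space, and an online algorithm pairs requests of opposite signs, paying for distances and for waiting times. Since 2017, the randomized competitive ratio has been known to lie between $\Omega(\sqrt{\log n/\log\log n})$ and $O(\log n)$ (Ashlagi et al., APPROX/RANDOM'17). The non-bipartite problem has a lower bound of $\Omega(\log n/\log\log n)$, and it has been open whether the bipartite problem is equally hard.

We show that it is not. We give a randomized $O(\log^{3/4}n\cdot\log\log n)$-competitive algorithm for every $n$-point metric, with no stochastic assumption on the input and no dependence on the aspect ratio or on the number of requests. On doubling metrics, on planar and minor-free metrics, and on Euclidean metrics of arbitrary dimension, the ratio improves to $O(\sqrt{\log n}\,(\log\log n)^2)$, which is optimal up to $\log\log n$ factors. The algorithm perturbs the costs by a random Lipschitz function of space and time. Without the perturbation, it is deterministic and $O(\log n)$-competitive, even when the metric is unknown.
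\end{abstract}

\section{Introduction}
Think of a dispatcher who assigns drivers to passengers. Both show up at unpredictable places and moments. The dispatcher may pair a passenger with a distant driver right away, or keep both of them waiting in case better partners turn up. The first choice incurs a \emph{connection cost} and the second a \emph{delay cost}, and the dispatcher would like their sum to be small.

This is the problem of Min-cost Bipartite Perfect Matching with Delays (MBPMD) \cite{ack,ashlagi}. Its input consists of $m$ requests, half positive and half negative, released over time in a metric space with $n$ points. Pairing two requests of opposite signs costs their distance plus the time that each has waited. Dropping the signs gives the MPMD problem of Emek, Kutten and Wattenhofer \cite{ekw}. For randomized algorithms on a known metric, the two problems are understood to very different degrees:
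\begin{itemize}
\item[-] for MPMD, there is an $O(\log n)$-competitive algorithm \cite{ack} and a lower bound of $\Omega(\log n/\log\log n)$ \cite{ashlagi};
\item[-] for MBPMD, there is an $O(\log n)$-competitive algorithm \cite{ack,ashlagi}, but the lower bound, which holds already on the line, is only $\Omega(\sqrt{\log n/\log\log n})$ \cite{ashlagi}.
\end{itemize}
Mari, Paw{\l}owski, Ren and Sankowski \cite{mari} got past the logarithmic barrier for MPMD by assuming Poisson arrivals. They left the bipartite case open, pointing out that queues of requests of one sign build up there. Signs, however, also provide structure that MPMD lacks, which suggests a more basic question: \emph{can the logarithmic barrier be broken for MBPMD with no assumption on the arrivals at all?}

\paragraph{Our contribution.}
We show that it can, on every metric.

\begin{restatable}{theorem}{thmgeneral}\label{thm:general}
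On every $n$-point metric space, MBPMD admits a randomized algorithm with competitive ratio $O(\log^{3/4}n\cdot\log\log n)$.
\end{restatable}

Thus the bipartite problem is asymptotically easier than the non-bipartite one. For several standard classes of metrics, we match the lower bound of \cite{ashlagi} up to $\log\log n$ factors.

\begin{restatable}{theorem}{thmspecial}\label{thm:special}
MBPMD admits a randomized algorithm with competitive ratio $O(\sqrt{\log n}\,(\log\log n)^2)$ on $n$-point metrics of bounded doubling dimension, on $n$-point metrics induced by weighted graphs excluding a fixed minor, and on $n$-point subsets of Euclidean space of any dimension.
\end{restatable}

The idea is as follows. Take a function $\Phi$ on space-time, and add $\Phi(q)-\Phi(p)$ to the cost of pairing a positive request $p$ with a negative request $q$. We call $\Phi$ a \emph{tilt}. It changes the costs of all perfect matchings by the same amount, but it does affect which partial matchings look best. The difficult inputs contain long alternating paths that can be matched in two ways at nearly equal cost, so that an algorithm may have to change its mind at each of $\log n$ scales. A random tilt breaks these ties. Its components at different scales add up like the steps of a random walk, so each can have slope about $1/\sqrt{\log n}$ while $\Phi$ stays Lipschitz.

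There are two obstacles. First, a union bound over all pairs of points would cost another factor of $\sqrt{\log n}$ in the Lipschitz constant, and erase the gain. We avoid this by a new way of gluing scales, in which every ball has an image of small Gaussian width. Second, a Lipschitz function separates points poorly at scales where the metric grows quickly. We show that each such scale adds only a constant to the competitive ratio. The exponent $3/4$ comes from choosing the best threshold for quick growth.

If every scale is treated in the second way, no tilt is needed, and we obtain the following.

\begin{restatable}{theorem}{thmdet}\label{thm:det}
MBPMD admits a deterministic algorithm that does not know the metric in advance and has competitive ratio $O(\log n)$, where $n$ is the number of distinct locations in the input.
\end{restatable}

We do not determine the optimal ratio on general metrics, and we make no claims about running time.

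\paragraph{Related work.}
The randomized algorithms of \cite{ekw,ack,ashlagi} begin with a tree embedding \cite{frt}, which already loses a factor of $\log n$. For deterministic algorithms on unknown metrics, the first guarantees were polynomial in $m$ \cite{bks,bkls,ajf}. For MPMD, Dufay and Wattenhofer \cite{dw} obtained $O(\log^5m)$ and Ahmadian et al.\ \cite{ahmadian} obtained $O(\log m)$. The closest work to ours is that of Kuo \cite{kuo}, who proved a deterministic $O(\log m)$ bound for both problems. Theorem \ref{thm:det} replaces $m$ by $n\le m$ in the bipartite case.

Our algorithm draws on several known ideas. An auxiliary matching maintained by alternating paths appears in \cite{raghvendra,kuo}, the space-time metric in \cite{bks,ajf}, and a slowed growth of duals in \cite{ahmadian}. The update rule has the form of a generalized work function algorithm \cite{burley}. Random linear perturbations underlie Follow the Perturbed Leader \cite{kv} and the Steiner point algorithm for chasing convex bodies \cite{sellke}. On the geometric side, random Lipschitz functions that separate points were studied in \cite{mr}. We index scales by volume as in measured descent \cite{klmn}. Our flattening map is an entropic relative of the regularization of Lasry and Lions \cite{ll}, and we analyze it with the information inequality of Russo and Zou \cite{rz}.

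\paragraph{Paper Organization.}
Section \ref{sec:prelim} fixes notation. Section \ref{sec:algorithms} describes the algorithm, states the two main lemmas and derives the theorems from them. Section \ref{sec:upper} proves the first lemma, and Sections \ref{sec:gluing} and \ref{sec:tilt} prove the second. Section \ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Problem statement.}
Let $(\X,d)$ be a metric space with $n\ge2$ points. A request $w$ has a location $\ell(w)\in\X$, an arrival time $t(w)\ge0$ and a sign $\sg(w)\in\{1,-1\}$. The input is a finite sequence with equally many requests of each sign, whose length is unknown to the algorithm. Matching a positive request $p$ with a negative request $q$ at time $t\ge\max\{t(p),t(q)\}$ is irrevocable, and costs $d(\ell(p),\ell(q))+(t-t(p))+(t-t(q))$. A request is \emph{pending} from its arrival until it is matched. When the time $t$ is understood, $a(w):=t-t(w)$ is the \emph{age} of $w$. We abbreviate $d(\ell(u),\ell(v))$ to $d(u,v)$.

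We regard requests as points of the \emph{space-time} $\Z:=\X\times\R$, with the metric
\[
D\big((x,t),(y,t')\big):=d(x,y)+|t-t'|.
\]
The offline optimum $\OPT$ is the minimum $D$-length of a perfect matching between positive and negative requests. An algorithm is $C$-competitive if its expected cost is at most $C\cdot\OPT$ on every input fixed in advance. The metric is known to the algorithm, except in Theorem \ref{thm:det}.

For a set $W$ of requests, let $\nu(W):=\sum_{w\in W}\sg(w)\delta_{\ell(w)}$. We write $\|\cdot\|$ for the transportation norm on signed measures on $\X$ of total mass zero. For a sum of positive and negative unit masses, it equals the minimum $d$-cost of a perfect matching between them.

\paragraph{Scales.}
Logarithms are binary unless written $\ln$. Let $V:=\lfloor\log n\rfloor$ and $N:=\max\{\lceil\log n\rceil,N_0\}$, where $N_0$ is a sufficiently large absolute constant. For $j\in\mathbb Z$, let $L_j:=2^j$. The closed ball in $\X$ with center $x$ and radius $r$ is $\ball(x,r)$.

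\begin{definition}
For $0\le i\le V$, let $R_i(x)$ be the least $r$ with $|\ball(x,r)|\ge2^i$. A point $x$ is \emph{$j$-active} if $R_i(x)\in[L_j/40,17L_j]$ for some $1\le i\le V$.
\end{definition}

Each $R_i$ is $1$-Lipschitz, and each point is $j$-active for only $O(N)$ values of $j$.

\paragraph{Probabilistic tools.}
The \emph{Gaussian width} of a finite subset $S$ of a Euclidean space is $\gw(S):=\E\max_{y\in S}\langle\gamma,y\rangle$, where $\gamma$ is a standard Gaussian vector. It is translation invariant, and $\gw((f+f')(Y))\le\gw(f(Y))+\gw(f'(Y))$ for maps $f,f'$ on a finite set $Y$. If $S$ consists of at most $n$ points in a ball of radius $r$, then
\begin{equation}\label{eq:crude}
\gw(S)\le r\sqrt{2\ln n}.
\end{equation}
The first two facts below can be found in \cite[Chapters 7 and 8]{vershynin}, and the third in \cite{krengel}.

\begin{proposition}[Sudakov--Fernique]\label{prop:sf}
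If $T$ is a $\Lambda$-Lipschitz map between Euclidean spaces, then $\gw(T(S))\le\Lambda\,\gw(S)$.
\end{proposition}

\begin{proposition}[Talagrand's comparison inequality]\label{prop:talagrand}
Let $(Y_y)_{y\in S}$ be centered random variables such that $Y_y-Y_{y'}$ has subgaussian norm at most $\sigma|y-y'|$ for all $y,y'$. For every $u\ge0$, with probability at least $1-2e^{-u^2}$,
\[
\max_{y,y'\in S}|Y_y-Y_{y'}|=O\big(\sigma\,(\gw(S)+u\,{\rm diam}(S))\big).
\]
\end{proposition}

\begin{proposition}[maximal ergodic inequality]\label{prop:ergodic}
If $(Y(t))_{t\in\R}$ is a stationary, nonnegative, integrable process with continuous paths, then $\prob\big(\sup_{t>0}\frac1t\int_0^tY>b\big)\le\E[Y(0)]/b$ for all $b>0$.
\end{proposition}

\section{Sublogarithmic competitive algorithms}\label{sec:algorithms}
We first describe the algorithm for a given tilt. We then state what we need from a random tilt (Lemma \ref{lem:upper}) and when such a tilt exists (Lemma \ref{lem:tilt}), and deduce the theorems.

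\subsection{The Tilt algorithm}
The algorithm has two parameters, a $\frac12$-Lipschitz function $\Phi:\Z\to\R$ and a small number $\lambda>0$. The \emph{tilted cost} of an edge between a positive request $p$ and a negative request $q$ is
\[
c(p,q):=D(p,q)-\Phi(p)+\Phi(q)\in\big[\tfrac12D(p,q),\tfrac32D(p,q)\big].
\]
The tilted cost of a set of edges is the sum of their tilted costs. The \emph{length} of an edge always means its $D$-length. For a matching $M$ on the requests that have arrived by time $t$, let $\free(M)$ be the set of those requests that $M$ does not cover, and let
\[
C_t(M):=c(M)+\lambda\sum_{w\in\free(M)}a(w).
\]
Algorithm \ref{alg:tilt} keeps an auxiliary matching $M$, which it may revise freely. It does so when the decrease in $C_t$ is at least $\lambda$ times the distance by which the free requests move. The real matching follows the auxiliary one lazily.

\begin{algorithm}[ht]
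\caption{Tilt}\label{alg:tilt}
\KwIn{A sequence of requests, a tilt $\Phi$, a rate $\lambda$.}
\KwOut{A perfect matching between positive and negative requests.}
$M\gets\emptyset$\;
\For{every time $t$}{
among the matchings $\widehat M$ on the arrived requests that minimize $C_t(\widehat M)+\lambda\|\nu(\free(\widehat M))-\nu(\free(M))\|$, take one with the most edges, preferring $M$ itself, and set $M\gets\widehat M$\;
\If{a request has arrived or $M$ has changed}{
let $W$ be the set of pending requests\;
compute a minimum $d$-cost perfect matching between the positive and the negative unit masses in $\nu(\free(M))-\nu(W)$, with one mass for each element of $\free(M)$ and one for each element of $W$\;
whenever it joins two masses that come from $W$, match these two requests\;
}
}
\end{algorithm}

The algorithm is well defined. By the triangle inequality, repeating an update at the same time changes nothing. Between arrivals, $C_t(\widehat M)-C_t(M)$ is affine in $t$ with slope $2\lambda(|M|-|\widehat M|)$, so the next change comes strictly later and increases $|M|$. Hence there are finitely many changes, and $M$ is eventually perfect. We write $M_t$ for the auxiliary matching at time $t$.

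\subsection{Random tilts}
We want a tilt that can absorb a small extra perturbation at any one scale without much change in its distribution. The perturbation should separate most pairs of points at that scale. Below, $C_0\ge1$ is an absolute constant fixed in Section \ref{sec:tilt}, and $\mu_j:=\lambda L_j$.

\begin{definition}\label{def:tilt}
A \emph{$(\lambda,\beta)$-tilt} is a random $\frac12$-Lipschitz function $\Phi:\Z\to\R$, determined by a seed $\omega$, with the following property. For every $j$ there are a set $G_j\subseteq\Z$, determined by $\omega$, and a $\frac12$-Lipschitz function $\Phi_j$, determined by $\omega$ and fresh randomness, such that, with $\Xi_j:=\Phi_j-\Phi$:
\begin{itemize}
\item[(T1)] the law of $\Phi_j$ is at most twice the law of $\Phi$;
\item[(T2)] $|\Xi_j|\le C_0\mu_j$ everywhere;
\item[(T3)] if $z,z'\in G_j$ and $L_j/1000\le D(z,z')\le L_j$, then $\prob\big(\Xi_j(z')-\Xi_j(z)\ge30\mu_j\mid\omega\big)\ge1/C_0$;
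\item[(T4)] for every $(x,t)\in\Z$, the sum of $\prob((x,t)\notin G_j)$ over those $j$ for which $x$ is $j$-active is at most $\beta$.
\end{itemize}
\end{definition}

The algorithm samples $\Phi$ once, before the first request. The functions $\Phi_j$ and the sets $G_j$ are used only in the analysis.

\begin{restatable}{lemma}{lemupper}\label{lem:upper}
There is an absolute constant $\lambda_0>0$ such that, for $\lambda\le\lambda_0$, the Tilt algorithm with a $(\lambda,\beta)$-tilt has expected cost $O(1/\lambda+\beta)\cdot\OPT$.
\end{restatable}

We build tilts out of maps that each deal with a single scale.

\begin{definition}
The metric is \emph{$(\alpha,\beta)$-separable} if for every $j$ there are a set $\X_j\subseteq\X$ and a $1$-Lipschitz map $F_j$ from $\X$ to a Euclidean space, with $|F_j|\le L_j$, such that
\begin{itemize}
\item[-] $|F_j(x)-F_j(y)|\ge L_j/\alpha$ whenever $x,y\in\X_j$ and $d(x,y)\ge L_j/2000$;
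\item[-] each point lies outside $\X_j$ for at most $\beta$ values of $j$.
\end{itemize}
\end{definition}

\begin{restatable}{lemma}{lemtilt}\label{lem:tilt}
If the metric is $(\alpha,\beta)$-separable and $1\le\alpha\le N$, then there is a $(\lambda,\beta+O(1))$-tilt with $\lambda\le\lambda_0$ and $1/\lambda=O(\alpha\sqrt N\log^2N)$.
\end{restatable}

\subsection{Proofs of the main theorems}
We use a standard construction \cite{rao}. Let $\Delta_j:=L_j/4000$, let $\mathcal P$ be a random partition of $\X$ into clusters of diameter at most $\Delta_j$, and let $\mathcal P(x)$ be the cluster of $x$. Take orthonormal vectors $e_Y$ for $Y\subseteq\X$, and set
\[
F_j(x):=\tfrac1{\sqrt2}\min\{d(x,\X\setminus\mathcal P(x)),L_j\}\cdot e_{\mathcal P(x)}.
\]
We view $F_j(x)$ as an element of the Euclidean space of vector-valued functions of $\mathcal P$, with norm $(\E|\cdot|^2)^{1/2}$. This map is $1$-Lipschitz and $|F_j|\le L_j$. Say that $x$ is \emph{$r$-padded}, for $r\le L_j$, if $\prob(\ball(x,r)\subseteq\mathcal P(x))\ge1/2$. In that case $|F_j(x)-F_j(y)|\ge r/2$ whenever $d(x,y)\ge L_j/2000$, since $x$ and $y$ never share a cluster.

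\thmgeneral*
\begin{proof}
Mendel and Naor \cite[Lemma 3.1]{mn} show that the partition of Calinescu, Karloff and Rabani, with diameter bound $\Delta_j$, satisfies
\[
\prob\big(\ball(x,r)\subseteq\mathcal P(x)\big)\ge\left(\frac{|\ball(x,\Delta_j/8)|}{|\ball(x,\Delta_j)|}\right)^{16r/\Delta_j}\qquad\text{for all $x$ and }0<r\le\Delta_j/8.
\]
For $\kappa\ge1$, let $\X_j$ consist of the points $x$ with $|\ball(x,\Delta_j)|\le2^\kappa|\ball(x,\Delta_j/8)|$. These points are $\Delta_j/(16\kappa)$-padded. For fixed $x$, the logarithms of the ratios $|\ball(x,\Delta_j)|/|\ball(x,\Delta_j/8)|$ sum to at most $3\log n$. So the metric is $(O(\kappa),3N/\kappa)$-separable. Take $\kappa=N^{1/4}/\log N$. Lemmas \ref{lem:upper} and \ref{lem:tilt} give the ratio $O(\kappa\sqrt N\log^2N+N/\kappa)=O(N^{3/4}\log N)$.
\end{proof}

\thmspecial*
\begin{proof}
Doubling metrics \cite{gkl} and minor-free metrics \cite{kpr,rao} have, for every $\Delta>0$, a random partition into clusters of diameter at most $\Delta$ in which every point is $\Omega(\Delta)$-padded. The constant depends only on the dimension or on the minor. For a Euclidean metric, the Gaussian kernel is positive semidefinite, so there is a map with $\langle F_j(x),F_j(y)\rangle=L_j^2\exp(-d(x,y)^2/2L_j^2)$. It satisfies $|F_j(x)-F_j(y)|^2=2L_j^2(1-\exp(-d(x,y)^2/2L_j^2))$.

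In all three cases the metric is $(\alpha,0)$-separable for a constant $\alpha$. If $\alpha\le N$, we apply Lemmas \ref{lem:upper} and \ref{lem:tilt}. Otherwise $n$ is bounded and Theorem \ref{thm:general} suffices.
\end{proof}

\thmdet*
\begin{proof}
Run Tilt with $\Phi=0$ and $\lambda=\lambda_0$. It uses only distances between requests that have arrived. Let $\X$ be the set of requested locations. With $\Phi_j=0$ and $G_j=\emptyset$, the zero function is a $(\lambda_0,O(N))$-tilt, and Lemma \ref{lem:upper} applies.
\end{proof}

\section{Upper bound on the Tilt solution}\label{sec:upper}
This section is devoted to the following statement.

\lemupper*

\noindent We compare $M_t$ with a matching $M'_t$ that is exactly optimal at each moment, and whose free requests are easy to count. Any excess of free requests in $M_t$ comes from long alternating paths on which the two matchings are nearly tied. We then construct nearly optimal dual solutions that have large slack on such paths, which limits their number.

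We choose $\lambda_0$ small enough, in terms of $C_0$, for all numerical inequalities in this section. Unless we say otherwise, the seed $\omega$ is fixed and $t$ is not an arrival time.

\subsection{Free requests}

\begin{claim}\label{cl:cost}
Tilt matches all requests, and its cost is at most $2\int_0^\infty|\free(M_t)|\,dt$.
\end{claim}
\begin{proof}
After the real matches are made, each pending request is joined in the computed matching to a distinct element of $\free(M_t)$. So at most $|\free(M_t)|$ requests are pending. Hence all requests are eventually matched, and the delay cost is at most $\int|\free(M_t)|\,dt$.

The \emph{movement} of an update is $\|\nu(\free(\widehat M))-\nu(\free(M))\|$. The quantity $\|\nu(\free(M))-\nu(W)\|$ starts at zero and is unaffected by arrivals. An update raises it by at most its movement, and real matches lower it by at least their connection cost. So the connection cost is at most the total movement.

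Finally, $C_t(M_t)$ is nonnegative, starts at zero and is unaffected by arrivals. It grows at rate $\lambda|\free(M_t)|$, and each update lowers it by at least $\lambda$ times its movement. So the total movement is at most $\int|\free(M_t)|\,dt$.
\end{proof}

Let $M'_t$ minimize $c(M)+\frac\lambda2\sum_{w\in\free(M)}a(w)$ over the matchings $M$ on the requests that have arrived, with ties broken by a fixed order.

\begin{claim}\label{cl:reference}
$\int_0^\infty|\free(M'_t)|\,dt\le3\,\OPT/\lambda$.
\end{claim}
\begin{proof}
The minimum value does not change when a request arrives. Indeed, an edge from the new request to a request $w$ has tilted cost at least $a(w)/2$, so deleting it does not increase the objective. Between arrivals, the minimum grows at rate $\frac\lambda2|\free(M'_t)|$. It starts at zero and ends at a value of at most $\frac32\OPT$.
\end{proof}

\subsection{Alternating paths}
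Given two matchings $A$ and $B$, direct the edges of $A\setminus B$ from positive to negative and the edges of $B\setminus A$ from negative to positive. The components of $A\triangle B$ are then directed paths and cycles. An \emph{$(A,B)$-path} is any directed path with at least one edge in this graph.

\begin{claim}\label{cl:stable}
Let $B$ be $M_t$ or $M'_t$, and let $A$ be any matching.
\begin{itemize}
\item[(a)] Every edge of $B$ has length at most $8\lambda$ times the age of either endpoint.
\item[(b)] If $Q$ is a cycle of $A\triangle B$, then $c(A\cap Q)\ge c(B\cap Q)$.
\item[(c)] If $Q$ is an $(A,B)$-path from $u$ to $v$ whose vertices have all arrived, then
\[
c(A\cap Q)\ge c(B\cap Q)-\lambda\big(2a(u)+2a(v)+d(u,v)\big).
\]
\end{itemize}
\end{claim}
\begin{proof}
Let $\widehat B$ be a matching on the arrived requests. By the definitions of $M_t$ and $M'_t$, we have $c(\widehat B)\ge c(B)$ if both have the same free requests. This gives (b). If their sets of free requests differ in exactly two requests $u,v$, then the same definitions give
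\begin{equation}\label{eq:stable}
c(\widehat B)\ge c(B)-\lambda\big(a(u)+a(v)+d(u,v)\big).
\end{equation}
Deleting an edge $uv$ of $B$ yields $\frac12D(u,v)\le\lambda(2a(u)+D(u,v))$, which gives (a).

For (c), if an end of $Q$ is covered by an edge of $B$ that is not in $Q$, add that edge. Call the result $Q^+$. Then $B\triangle Q^+$ is a matching, $A\cap Q^+=A\cap Q$ and $c(B\cap Q^+)\ge c(B\cap Q)$. If $Q^+$ is a cycle, apply (b). Otherwise it is a path with ends $u^+,v^+$, and we apply \eqref{eq:stable}. By (a), $a(u^+)+d(u^+,u)\le a(u)+D(u^+,u)\le2a(u)$, and likewise for $v$. This gives (c).
\end{proof}

A \emph{surplus path} is a component of $M'_t\triangle M_t$ that is a path with both ends free in $M_t$. These are the only components with more edges in $M'_t$ than in $M_t$, so
\begin{equation}\label{eq:count}
|\free(M_t)|\le|\free(M'_t)|+2\cdot(\text{number of surplus paths}).
\end{equation}
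Let $Q$ be a surplus path with ends $p,q$. Flipping $Q$ in $M_t$, and then in $M'_t$, shows that
\[
\lambda\big(a(p)+a(q)-d(p,q)\big)\le c(M'_t\cap Q)-c(M_t\cap Q)\le\tfrac\lambda2\big(a(p)+a(q)\big).
\]
Therefore
\begin{equation}\label{eq:far}
d(p,q)\ge\tfrac12\big(a(p)+a(q)\big).
\end{equation}

We next assign a scale to each surplus path. At time $t$, a request $w$ is a \emph{$j$-anchor} if $a(w)\in[L_j,2L_j)$ and $R_i(\ell(w))\in[L_j/8,16L_j]$ for some $1\le i\le V$. The \emph{inner zone} $I_j(t)$ and the \emph{outer zone} $O_j(t)$ consist of the requests within $D$-distance $L_j/90$ and $L_j/30$, respectively, of some $j$-anchor. Requests in $O_j(t)$ have ages in $[\frac{29}{30}L_j,\frac{61}{30}L_j]$. So they have arrived, and by Claim \ref{cl:stable}(a) their edges in $M_t$ and $M'_t$ have length at most $L_j/1000$.

A \emph{$j$-segment} is an $(A,B)$-path, with $B\in\{M_t,M'_t\}$, such that
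\begin{itemize}
\item[-] its vertices lie in $O_j(t)$ and form a set of $D$-diameter at most $L_j/45$;
\item[-] its edges have length at most $L_j/1000$, and its ends are at $D$-distance at least $L_j/100$.
\end{itemize}

\begin{claim}\label{cl:anchor}
Every surplus path contains, for some $j$, a $j$-segment with $(A,B)=(M'_t,M_t)$ whose vertices lie in $I_j(t)$.
\end{claim}
\begin{proof}
Let $p,q$ be the ends of the path. We first show that the path contains an anchor. Suppose not. Then no vertex $w$ has $R_i(\ell(w))\in[a(w)/8,8a(w)]$ for any $i$. Let $i(w)$ be the largest $i$ with $R_i(\ell(w))<a(w)/8$, which exists because $R_0=0$. The ball $\ball(\ell(w),2a(w))$ has fewer than $2^{i(w)+1}$ points.

Consecutive vertices $w,w'$ satisfy $D(w,w')\le\min\{a(w),a(w')\}/100$ by Claim \ref{cl:stable}(a). Hence $R_{i(w)}(\ell(w'))<8a(w')$, which forces $R_{i(w)}(\ell(w'))<a(w')/8$. By symmetry $i(w)=i(w')$, so this index has a constant value $i$ along the path.

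Let $o(w)$ minimize $R_i$ over $\ball(\ell(w),a(w))$, with ties broken by a fixed order on $\X$. The balls of radius $R_i(\ell(w))$ around $\ell(w)$ and $o(w)$ each have at least $2^i$ points, and both lie in $\ball(\ell(w),2a(w))$. So they intersect, and $d(\ell(w),o(w))<a(w)/4$. For consecutive vertices, it follows that $o(w)\in\ball(\ell(w'),a(w'))$ and $o(w')\in\ball(\ell(w),a(w))$, so $o(w)=o(w')$. Thus $o(p)=o(q)$ and $d(p,q)<(a(p)+a(q))/4$, contradicting \eqref{eq:far}.

Let $w$ be a $j$-anchor on the path. By \eqref{eq:far}, the ends $p$ and $q$ cannot both be within $D$-distance $L_j/100$ of $w$. Walk from $w$ towards an end that is farther away, and stop at the first vertex at distance at least $L_j/100$ from $w$. The edges traversed have length at most $L_j/1000$, so all vertices visited are within $L_j/90$ of $w$. They form the required segment.
\end{proof}

\subsection{Dual solutions}
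For $\mu>0$, let $P_\Phi(\mu)$ be the minimum of $c(M)+\mu|\free(M)|$ over all matchings $M$ on the \emph{entire} input. In this context $\free(M)$ includes all requests of the input not covered by $M$. The function $P_\Phi$ is nondecreasing and takes values in $[0,\frac32\OPT]$.

A \emph{potential} is a function $g:\Z\to\R$ such that $\Phi+g$ is $1$-Lipschitz. Its \emph{value} is $\val(g):=\sum_w\sg(w)g(w)$, summed over the entire input. We use this notation for other functions as well. The \emph{slack} of an edge between a positive $p$ and a negative $q$ is
\[
\slack_g(p,q):=c(p,q)-g(p)+g(q)\ge0.
\]
For every matching $M$ on the input,
\begin{equation}\label{eq:weak}
c(M)+\mu|\free(M)|-\val(g)=\slack_g(M)+\sum_{w\in\free(M)}\big(\mu-\sg(w)g(w)\big).
\end{equation}
For every $(A,B)$-path $Q$ from $u$ to $v$, telescoping gives
\begin{equation}\label{eq:telescope}
\slack_g(A\cap Q)-\slack_g(B\cap Q)=c(A\cap Q)-c(B\cap Q)+g(v)-g(u).
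\end{equation}
The same holds for a cycle, without the last two terms.

\begin{claim}\label{cl:duality}
For every $\mu>0$ there is a potential $h$ with $|h|\le\mu$ and $\val(h)=P_\Phi(\mu)$.
\end{claim}
\begin{proof}
By linear programming duality for bipartite matching, there are numbers $y_w\le\mu$ with $y_p+y_q\le c(p,q)$ and $\sum_wy_w=P_\Phi(\mu)$. Let $\phi(z):=\min_q\{\Phi(q)-y_q+D(z,q)\}$, where $q$ ranges over negative requests. This function is $1$-Lipschitz and satisfies $\sg(w)(\phi(w)-\Phi(w))\ge y_w$ for all $w$. The pointwise median of $\Phi-\mu$, $\phi$ and $\Phi+\mu$ has the same two properties. Write it as $\Phi+h$. Then $\val(h)\ge P_\Phi(\mu)$, and \eqref{eq:weak} gives the reverse inequality.
\end{proof}

For each $j$ we now define a random potential $g_j$. Let $h_j$ be given by Claim \ref{cl:duality} for the tilt $\Phi$ and the penalty $\mu_j$, and let $h'_j$ be given by the same claim for $\Phi_j$ and $\mu_j$. Let $H_j$ be the set of requests $w$ such that $D(w,G_j)>2\mu_j$ and $R_i(\ell(w))\in[L_j/16,\frac{33}2L_j]$ for some $i$. The latter condition holds for every request in an outer zone $O_j(t)$. Distances to the empty set are infinite. Define
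\[
g'_j:=h'_j+\Xi_j,\qquad g''_j:={\rm median}\big\{-\tfrac12D(\cdot,H_j),\ h_j,\ \tfrac12D(\cdot,H_j)\big\}.
\]
Both are potentials for $\Phi$, since $\Phi+g'_j=\Phi_j+h'_j$ and $\Phi+g''_j$ is a median of $1$-Lipschitz functions. The function $g''_j$ vanishes on $H_j$, and equals $h_j$ at distance at least $2\mu_j$ from $H_j$.

Using an independent coin, let $g_j:=g''_j$ with probability $\lambda$, and $g_j:=g'_j$ otherwise. By (T2), $|g_j|\le(C_0+1)\mu_j$. Let $M^*_j$ be a matching attaining $P_\Phi((C_0+2)\mu_j)$. Its edges have tilted cost at most $2(C_0+2)\mu_j$, and hence length at most $L_j/1000$. By \eqref{eq:weak},
\begin{equation}\label{eq:gap}
\gap_j:=P_\Phi\big((C_0+2)\mu_j\big)-\val(g_j)\ \ge\ \slack_{g_j}(M^*_j)+\mu_j|\free(M^*_j)|.
\end{equation}

\begin{claim}\label{cl:gap}
With expectation over all randomness, including $\omega$, we have $\sum_j\E[\gap_j]=O(1+\lambda\beta)\cdot\OPT$.
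\end{claim}
\begin{proof}
Let $\Gamma_j(\Phi):=P_\Phi((2C_0+2)\mu_j)-P_\Phi(\mu_j)\ge0$. Every positive number lies in $O(1)$ of the intervals $[\mu_j,(2C_0+2)\mu_j]$, so $\sum_j\Gamma_j(\Phi)=O(\OPT)$ for every $\Phi$.

The tilted cost of a matching $M$ under $\Phi$ exceeds its tilted cost under $\Phi_j$ by $\val(\Xi_j)-\sum_{w\in\free(M)}\sg(w)\Xi_j(w)$. By (T2), it follows that
\[
P_\Phi\big((C_0+2)\mu_j\big)\le P_{\Phi_j}\big((2C_0+2)\mu_j\big)+\val(\Xi_j).
\]
So if $g_j=g'_j$, then $\gap_j\le\Gamma_j(\Phi_j)$. By (T1), $\E[\Gamma_j(\Phi_j)]\le2\,\E[\Gamma_j(\Phi)]$.

If $g_j=g''_j$, then $\gap_j\le\Gamma_j(\Phi)+\val(h_j-g''_j)$. We evaluate the last term along the edges of a fixed optimal offline matching. The function $h_j-g''_j$ is $2$-Lipschitz, so each edge contributes at most twice its length. It contributes nothing unless one of its endpoints is within $2\mu_j$ of $H_j$. Such an endpoint has a $j$-active location and is not in $G_j$. By (T4), $\sum_j\E[\val(h_j-g''_j)]\le4\beta\cdot\OPT$. As this case has probability $\lambda$, the claim follows.
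\end{proof}

\begin{claim}\label{cl:segment}
For every $j$-segment $Q$, we have $\E[\slack_{g_j}(A\cap Q)\mid\omega]\ge\mu_j/4000$.
\end{claim}
\begin{proof}
By Claim \ref{cl:stable}(c), every subpath $Q'$ of $Q$ satisfies
\begin{equation}\label{eq:thirteen}
c(A\cap Q')\ge c(B\cap Q')-13\mu_j.
\end{equation}
Let $Q_1$ be the shortest initial subpath of $Q$ whose ends are at distance at least $L_j/500$, and let $Q_2$ be the shortest final subpath with this property. Each stays within $3L_j/1000$ of the corresponding end of $Q$. So every vertex of $Q_1$ is at distance at least $L_j/250$ from every vertex of $Q_2$.

Suppose first that there are $u\in Q_1$ and $v\in Q_2$ outside $H_j$. Choose $z,z'\in G_j$ within $3\mu_j$ of $u$ and $v$, respectively. Then (T3) applies to $z,z'$. With probability at least $(1-\lambda)/C_0$, we have $g_j=g'_j$ and $\Xi_j(z')-\Xi_j(z)\ge30\mu_j$. Since $\Xi_j$ is $1$-Lipschitz and $|h'_j|\le\mu_j$, this implies $g_j(v)-g_j(u)\ge22\mu_j$. Applying \eqref{eq:telescope} and \eqref{eq:thirteen} to the subpath from $u$ to $v$ gives $\slack_{g_j}(A\cap Q)\ge9\mu_j$. The expected slack is thus at least $\mu_j/C_0$.

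Otherwise, all vertices of some $Q'\in\{Q_1,Q_2\}$ lie in $H_j$. We have $c(Q')\ge L_j/1000$, so \eqref{eq:thirteen} gives $c(A\cap Q')\ge L_j/4000$. With probability $\lambda$, the potential $g_j=g''_j$ vanishes on $Q'$, and slacks on $Q'$ equal tilted costs. The expected slack is thus at least $\mu_j/4000$.

In both cases the expected slack is at least $\mu_j/\max\{C_0,4000\}$. If $C_0>4000$, the constant $4000$ in the statement is to be replaced by $C_0$. Only the bound $\Omega(\mu_j)$ is used below.
\end{proof}

\subsection{Counting the surplus paths}
Claim \ref{cl:segment} places slack on edges of $M'_t$, whereas \eqref{eq:gap} controls the slack on edges of $M^*_j$. A second application of the same claim connects the two.

\begin{proof}[Proof of Lemma \ref{lem:upper}]
Fix $\omega$, $t$ and $j$, and write $g=g_j$. Let $n_j(t)$ be the number of surplus paths containing a $j$-segment in $I_j(t)$. Let $S_j(t)$ be the expected total slack, given $\omega$, of the edges of $M^*_j$ with both ends in $O_j(t)$. Let $e_j(t)$ and $e'_j(t)$ count the requests in $O_j(t)$ that are free in $M^*_j$ and in $M'_t$, respectively.

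Consider the subgraph of $M^*_j\triangle M'_t$ induced on $O_j(t)$. A \emph{piece} is a component of this subgraph that has an edge and meets $I_j(t)$. We first count the pieces that are paths. At most $e_j(t)+e'_j(t)$ of them have an end that is free in one of the two matchings. In any other such piece, an end $v$ has a second edge in $M^*_j\triangle M'_t$. That edge leaves $O_j(t)$ and has length at most $L_j/1000$. So the distance from $v$ to a vertex $w$ of the piece in $I_j(t)$ is at least
\[
L_j/30-L_j/1000-L_j/90>L_j/100.
\]
Walking from $w$ towards $v$ as in Claim \ref{cl:anchor}, we find in the piece a $j$-segment with $(A,B)=(M^*_j,M'_t)$. Pieces are disjoint, so by Claim \ref{cl:segment} the number of pieces that are paths is
\begin{equation}\label{eq:pieces}
O\big(S_j(t)/\mu_j+e_j(t)+e'_j(t)\big).
\end{equation}

Next let $Q$ be a piece. If it is a cycle, then $\slack_g(M'_t\cap Q)\le\slack_g(M^*_j\cap Q)$ by Claim \ref{cl:stable}(b). Suppose that it is a path from $u$ to $v$. Since $M'_t$ is an exact minimizer, inequality \eqref{eq:stable} holds for $B=M'_t$ without the distance term, and hence so does Claim \ref{cl:stable}(c). Together with \eqref{eq:telescope} and $|g|\le(C_0+1)\mu_j$, this gives
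\[
\slack_g(M'_t\cap Q)\le\slack_g(M^*_j\cap Q)+O(\mu_j).
\]
Every edge of $M'_t$ with both ends in $I_j(t)$ belongs either to $M^*_j$ or to a piece. By \eqref{eq:pieces}, the expected total slack of these edges is $O(S_j(t)+\mu_je_j(t)+\mu_je'_j(t))$. On the other hand, surplus paths are disjoint, so by Claim \ref{cl:segment} this expected slack is $\Omega(\mu_jn_j(t))$. Hence
\[
n_j(t)=O\big(S_j(t)/\mu_j+e_j(t)+e'_j(t)\big).
\]

A request belongs to $O_j(t)$ for a total time of at most $2L_j=2\mu_j/\lambda$. So \eqref{eq:gap} gives
\[
\int_0^\infty\big(S_j(t)/\mu_j+e_j(t)\big)\,dt\le\frac2\lambda\,\E[\gap_j\mid\omega].
\]
At any time, a request belongs to at most two outer zones, so $\sum_je'_j(t)\le2|\free(M'_t)|$. Combining these bounds with \eqref{eq:count} and Claim \ref{cl:anchor}, and averaging over $\omega$, we obtain
\[
\E\int_0^\infty|\free(M_t)|\,dt=O\Big(\E\int_0^\infty|\free(M'_t)|\,dt+\frac1\lambda\sum_j\E[\gap_j]\Big).
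\]
By Claims \ref{cl:reference} and \ref{cl:gap}, this is $O(1/\lambda+\beta)\cdot\OPT$. Claim \ref{cl:cost} finishes the proof.
\end{proof}

\section{Gluing the scales}\label{sec:gluing}
Placing the single-scale maps side by side, each restricted to its active points, gives an $O(\sqrt N)$-Lipschitz map. For the image of a ball of radius $r$, inequality \eqref{eq:crude} bounds the Gaussian width only by $O(rN)$. Here we perturb that map slightly so that the width is close to $r\sqrt N$.

\begin{lemma}\label{lem:gluing}
Let $F_j$, $j\in\mathbb Z$, be $1$-Lipschitz maps from $\X$ to Euclidean spaces with $|F_j|\le L_j$. There is a map $f=(f_j)_j$ from $\X$ to an orthogonal sum of Euclidean spaces, with finitely many nonzero components, such that:
\begin{itemize}
\item[(G1)] $f$ is $O(\sqrt N)$-Lipschitz, and $\gw(f(\ball(x,r)))=O(r\sqrt N\log^{3/2}N)$ for all $x$ and $r>0$;
\item[(G2)] $\sum_j|f_j(x)|/L_j=O(N)$ for all $x$;
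\item[(G3)] if $x$ is $j$-active, then $|f_j(x)|\ge L_j/2$, and $|f_j(x)-f_j(y)|\ge\frac12|F_j(x)-F_j(y)|-L_j/N^2$ for all $y\in\ball(x,L_j)$.
\end{itemize}
\end{lemma}

\subsection{Flattening a point set}
The main tool moves points by little more than $\eta$, and on average over $\eta$ it makes neighborhoods of radius at most $\eta$ thin. Its Lipschitz constant is close to $1$, which lets us apply it repeatedly.

\begin{claim}\label{cl:flatten}
Let $(u_x)_{x\in\X}$ be points of a Euclidean space $\mathcal H$, and let $0<\theta\le1/2$. There are maps $T_\eta$, $\eta>0$, from $\mathcal H$ to the convex hull of these points, and nonincreasing functions $\psi_x:(0,\infty)\to[-\ln n,0]$, such that:
\begin{itemize}
\item[(a)] $T_\eta$ is $(1-\theta)^{-1}$-Lipschitz and depends continuously on $\eta$;
\item[(b)] $|T_\eta(u_x)-u_x|\le\eta\sqrt{\ln n}$ for all $x$;
\item[(c)] if $Y\subseteq\X$ and $|u_y-u_x|\le r\le\eta$ for all $y\in Y$, then
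\[
\gw\big(\{T_\eta(u_y):y\in Y\}\big)=O\Big(r\sqrt{\big(1+\psi_x(\eta)-\psi_x(2\eta)\big)/\theta}\Big).
\]
\end{itemize}
\end{claim}
\begin{proof}
In this proof, $p$ and $q$ denote probability vectors on $\X$. Let $m(p):=\sum_kp_ku_k$, and for $z\in\mathcal H$ let
\[
E_z(p):=(1-\theta)|m(p)-z|^2+\theta\sum_kp_k|u_k-z|^2,\qquad J_z(p):=\frac{E_z(p)}{\eta^2}+\sum_kp_k\ln p_k.
\]
The function $J_z$ is strictly convex. Its minimizer $p^z$ has full support and is continuous in $\eta$. Set $T_\eta(z):=m(p^z)$ and $\psi_x(\eta):=\min_pJ_{u_x}(p)$. The point mass at $x$ shows that $\psi_x\le0$, and $\psi_x$ is clearly nonincreasing and at least $-\ln n$. For $z=u_x$, Jensen's inequality gives $|m(p^z)-z|^2\le E_z(p^z)\le\eta^2\ln n$, which is (b).

Let $p=p^z$ and $q=p^{z'}$. The derivative of $J_z$ along the simplex vanishes at $p$, so
\begin{equation}\label{eq:bregman}
J_z(q)-J_z(p)=(1-\theta)\frac{|m(q)-m(p)|^2}{\eta^2}+\KL(q\|p),
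\end{equation}
where $\KL(q\|p)=\sum_kq_k\ln(q_k/p_k)\ge0$. The symmetric identity holds for $J_{z'}$. Moreover, $E_z(\cdot)=E_0(\cdot)-2\langle z,m(\cdot)\rangle+|z|^2$, so
\begin{equation}\label{eq:monotone}
\big(J_z(q)-J_z(p)\big)+\big(J_{z'}(p)-J_{z'}(q)\big)=\frac{2\langle z'-z,m(q)-m(p)\rangle}{\eta^2}.
\end{equation}
Together these give $(1-\theta)|m(q)-m(p)|\le|z'-z|$, which is (a).

For (c), take $z=u_x$ and $z'=u_y$ with $y\in Y$. By (a) and \eqref{eq:monotone}, $J_z(q)-J_z(p)\le4r^2/\eta^2\le4$. By \eqref{eq:bregman}, $\KL(q\|p)\le\kappa_1:=4r^2/\eta^2$. Also,
\[
\frac{E_z(q)}{\eta^2}+\sum_kq_k\ln q_k\le\psi_x(\eta)+4\qquad\text{and}\qquad\frac{E_z(q)}{4\eta^2}+\sum_kq_k\ln q_k\ge\psi_x(2\eta).
\]
Subtracting, and writing $v_k:=u_k-z$, we get
\[
\sum_kq_k|v_k|^2\le\frac{E_z(q)}\theta\le\kappa_2:=\frac{4\eta^2}{3\theta}\big(4+\psi_x(\eta)-\psi_x(2\eta)\big).
\]
Fix $b>0$ and put $\zeta_k:=b\langle\gamma,v_k\rangle-b^2|v_k|^2/2$, so that $\E e^{\zeta_k}=1$. Summing Young's inequality $q_k\zeta_k\le q_k\ln(q_k/p_k)-q_k+p_ke^{\zeta_k}$ over $k$ gives
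\[
b\langle\gamma,T_\eta(u_y)-z\rangle\le\kappa_1+\frac{b^2\kappa_2}2-1+\sum_kp_ke^{\zeta_k}.
\]
The right side does not depend on $y$. Taking the maximum over $y$ and then the expectation bounds the width by $\kappa_1/b+b\kappa_2/2$. The best $b$ gives $\sqrt{2\kappa_1\kappa_2}$, which is (c).
\end{proof}

\subsection{Flattening blocks of scales}

\begin{proof}[Proof of Lemma \ref{lem:gluing}]
\emph{Stages.} For $1\le i\le V$, let $\rho_i(x):=\min_{i\le k\le V}2^{i-k}R_k(x)$. These functions are positive and $1$-Lipschitz, with $\rho_V=R_V$ and $\rho_i=\min\{R_i,\rho_{i+1}/2\}$. For each $x$ and $k\ge1$, some $\rho_i(x)$ lies in $[R_k(x),2R_k(x))$. To see this, take the least $i\ge k$ with $\rho_i(x)\ge R_k(x)$. If $i=k$, equality holds. Otherwise $\rho_{i-1}(x)<R_k(x)\le R_{i-1}(x)$, so $\rho_i(x)=2\rho_{i-1}(x)<2R_k(x)$.

Let $\chi_j:\R\to[0,1]$ be an $O(1/L_j)$-Lipschitz function that equals $1$ on $[L_j/40,40L_j]$ and vanishes outside $[L_j/80,80L_j]$. Define
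\[
U_{i,j}(x):=\chi_j(\rho_i(x))\cdot\big(F_j(x),L_j\big),\qquad U_i:=(U_{i,j})_j.
\]
For given $i$ and $x$, only $O(1)$ components are nonzero. Hence $U_i$ is $O(1)$-Lipschitz, and
\begin{equation}\label{eq:stage}
|U_i(x)|=O(\rho_i(x)),\qquad\sum_j|U_{i,j}(x)|/L_j=O(1).
\end{equation}

\medskip\noindent\emph{Blocks.} Let $s_0:=\lceil10\log N\rceil$ and $\theta:=1/\log N$. For $s=s_0,2s_0,4s_0,\dots$, a \emph{block of size $s$} is a nonempty set of the form $\{ks+1,\dots,(k+1)s\}\cap\{1,\dots,V\}$. We stop at the first $s\ge V$. The blocks form a tree with at most $\log N$ levels, in which each block has at most two children.

We define maps $U_I$ and $\tU_I$ from the leaves up. For a leaf $I$, let $U_I:=(U_i)_{i\in I}$. For any other block, let $U_I$ be the concatenation of the maps $\tU_{I'}$ of its children. Let $T_\eta$ be given by Claim \ref{cl:flatten} for the points $U_I(x)$. If $I$ has size $s$ and least element $b$, set
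\[
\mathcal J(x):=[\log\rho_b(x)-2s,\ \log\rho_b(x)-s],\qquad T^x:=\frac1s\int_{\mathcal J(x)}T_{2^\tau}\,d\tau,\qquad\tU_I(x):=T^x(U_I(x)).
\]
Let $f$ be the map $\tU_I$ of the root. Like $(U_i)_i$, it has components $f_{i,j}$, and we put $f_j:=(f_{i,j})_i$.

Each $T^x$ is $(1-\theta)^{-1}$-Lipschitz. By Claim \ref{cl:flatten}(b) and $2^{-s}\le N^{-10}$,
\begin{align}
|\tU_I(x)-U_I(x)|&\le N^{-9}\rho_b(x),\label{eq:close}\\
|\tU_I(y)-T^x(U_I(y))|&\le\frac{\sqrt N}s\int_{\mathcal J(x)\triangle\mathcal J(y)}2^\tau\,d\tau\le N^{-9}d(x,y).\label{eq:freeze}
\end{align}
For \eqref{eq:freeze}, we subtracted $U_I(y)$ from both integrands, and used that the last integral is at most $3\cdot2^{-s}|\rho_b(x)-\rho_b(y)|$.

\medskip\noindent\emph{Properties (G2) and (G3).} Every step takes convex combinations, so $(f_{i,j}(x))_j$ lies in the convex hull of $U_i(\X)$. The second bound in \eqref{eq:stage} is preserved by convex combinations, and summing it over $i$ gives (G2).

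Summing \eqref{eq:close} over the blocks that contain $i$ gives $|f_{i,j}(x)-U_{i,j}(x)|\le N^{-8}\rho_i(x)$ for all $x$. Now let $x$ be $j$-active, and choose $i$ with $\rho_i(x)\in[L_j/40,34L_j]$. Then $U_{i,j}(x)=(F_j(x),L_j)$. For $y\in\ball(x,L_j)$, put $\varepsilon:=1-\chi_j(\rho_i(y))$. We have
\[
|U_{i,j}(x)-U_{i,j}(y)|\ge\max\big\{\varepsilon L_j,\ |F_j(x)-F_j(y)|-\varepsilon L_j\big\}\ge\tfrac12|F_j(x)-F_j(y)|.
\]
Since $\rho_i(x)$ and $\rho_i(y)$ are at most $35L_j$, property (G3) follows.

\medskip\noindent\emph{Property (G1).} By \eqref{eq:freeze}, ${\rm Lip}(\tU_I)\le(1-\theta)^{-1}{\rm Lip}(U_I)+N^{-9}$. Squared Lipschitz constants are subadditive under concatenation, and $(1-\theta)^{-\log N}=O(1)$. So for a block of size $s$, both $U_I$ and $\tU_I$ are $O(\sqrt s)$-Lipschitz. In particular, $f$ is $O(\sqrt N)$-Lipschitz.

Fix $Y=\ball(x,r)$ and write $W_I:=\gw(\tU_I(Y))$. By \eqref{eq:freeze} and \eqref{eq:crude},
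\begin{equation}\label{eq:width}
W_I\le\gw\big(T^x(U_I(Y))\big)+r.
\end{equation}
Let $i^*$ be the largest index with $\rho_{i^*}(x)\le r$, or $0$ if there is none. There are three kinds of blocks.
\begin{itemize}
\item[-] A block is \emph{low} if all its indices are at most $i^*$. For $y\in Y$ and $i\le i^*$, we have $\rho_i(y)\le2^{i-i^*}\rho_{i^*}(y)\le2^{i-i^*}\cdot2r$. By \eqref{eq:stage} and \eqref{eq:close}, $|\tU_I(y)|=O(\sum_{i\in I}\rho_i(y))=O(r)$. So $W_I=O(r\sqrt N)$ by \eqref{eq:crude}.

\item[-] A block of size $s$ is \emph{high} if its least element $b$ exceeds $i^*+3s$. Then $\rho_b(x)>2^{3s}r$, so $2^\tau\ge2^sr$ for all $\tau\in\mathcal J(x)$. The set $U_I(Y)$ lies within distance $O(r\sqrt s)\le2^sr$ of $U_I(x)$, so Claim \ref{cl:flatten}(c) applies for each such $\tau$. Since $\psi_x$ is nonincreasing with values in $[-\ln n,0]$, we have $\int_\R(\psi_x(2^\tau)-\psi_x(2^{\tau+1}))\,d\tau\le\ln n$. By \eqref{eq:width}, subadditivity of the width and Jensen's inequality,
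\[
W_I=O\Big(r\sqrt s\cdot\sqrt{(1+(\ln n)/s)/\theta}\Big)=O\big(r\sqrt{N\log N}\big).
\]

\item[-] Every other block meets $\{i^*+1,\dots,i^*+3s\}$, so there are at most four of each size. For these, \eqref{eq:width} and Proposition \ref{prop:sf} give $W_I\le(1-\theta)^{-1}\gw(U_I(Y))+r$. If $I$ is a leaf, then $\gw(U_I(Y))=O(r\sqrt{s_0N})=O(r\sqrt{N\log N})$ by \eqref{eq:crude}. Otherwise, $\gw(U_I(Y))$ is at most the sum of $W_{I'}$ over the children $I'$ of $I$.
\end{itemize}
Unfold this recursion from the root, stopping at low blocks, high blocks and leaves. It visits $O(\log N)$ blocks, and the factors $(1-\theta)^{-1}$ along any branch multiply to $O(1)$. Hence $\gw(f(Y))=O(r\sqrt N\log^{3/2}N)$.
\end{proof}

\section{Construction of the random tilt}\label{sec:tilt}
It remains to establish the second main lemma.

\lemtilt*

\noindent We add up a random number of random waves at each scale. The sum $\Psi$ is well behaved around a typical point, and we replace it by a Lipschitz function that agrees with it at such points.

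Apply Lemma \ref{lem:gluing} to the maps $F_j$, and let $b_j(x):=\min\{1,2|f_j(x)|/L_j\}$. By (G2), $\sum_jb_j(x)=O(N)$. By (G3), $b_j(x)=1$ if $x$ is $j$-active. A \emph{$j$-wave} is the random function
\[
\xi(x,t):=\frac{L_j}\alpha\,b_j(x)\sin\Big(\frac{\alpha\langle\gamma,f_j(x)\rangle+t}{L_j}+\vartheta\Big),
\]
where $\gamma$ is a standard Gaussian vector and $\vartheta$ is independent and uniform on $[0,2\pi)$. Its law is symmetric, and invariant under shifts of time.

For each of the finitely many $j$ with $f_j\not\equiv0$, draw an independent integer that equals $k\ge0$ with probability $2^{-k-1}$. Let $k_j$ be the minimum of this integer and $\bar k:=\lceil\log N\rceil$, and draw $k_j$ independent $j$-waves. The seed $\omega$ is the list of all these waves, and $\Psi$ is their sum.

Let $K:=C_1\sqrt N\log^2N$, where $C_1$ is a large absolute constant. Say that $x$ \emph{sees} $y$ if $x=y$, or if $d(x,y)/3<R_i(x)\le4d(x,y)/3$ for some $i$. Of any two points, one sees the other. Indeed, let $r=d(x,y)>0$ and suppose that $|\ball(x,r/3)|\le|\ball(y,r/3)|$. These balls are disjoint, so $|\ball(x,4r/3)|\ge2|\ball(x,r/3)|$, and $x$ sees $y$. Define
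\[
\Psi^+(x,t):=\max_{y:\,x\text{ sees }y}\big\{\Psi(y,t)-Kd(x,y)\big\},\qquad\widetilde\Psi(z):=\inf_{z'\in\Z}\big\{\Psi^+(z')+KD(z,z')\big\}.
\]
Our tilt is $\Phi:=\widetilde\Psi/(2K)$. It is finite because $\Psi$ is bounded, and it is $\frac12$-Lipschitz. The map $\Psi\mapsto\widetilde\Psi$ does not increase distances in the supremum norm. We call $z$ \emph{exact} for the seed if $\widetilde\Psi(z)=\Psi(z)$.

\begin{claim}\label{cl:exact}
Every fixed $z=(x,t)$ is exact with probability at least $1-1/N$.
\end{claim}
\begin{proof}
Consider two events:
\begin{itemize}
\item[(i)] $|\Psi(x,t')-\Psi(x,t)|\le\frac K2|t'-t|$ for all $t'$;
\item[(ii)] $|\Psi(y,t')-\Psi(x,t')|\le\frac K2\big(d(x,y)+|t'-t|\big)$ for all $t'$ and all $y$ seen by $x$.
\end{itemize}
Suppose that both hold. By (ii), $\Psi^+(z)=\Psi(z)$, so $\widetilde\Psi(z)\le\Psi(z)$. Let $z'=(y,t')$. If $y$ sees $x$, then $\Psi^+(z')\ge\Psi(x,t')-Kd(x,y)\ge\Psi(z)-KD(z,z')$ by (i). If $x$ sees $y$, then $\Psi^+(z')\ge\Psi(z')\ge\Psi(z)-KD(z,z')$ by (i) and (ii). So $z$ is exact. We bound the failure probabilities conditionally on the numbers $k_j$.

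For (i), the derivative $\partial_t\Psi(x,\cdot)$ is a stationary process. At a fixed time it is a sum of independent symmetric terms, of which at most $\bar k$ come from scale $j$, each bounded by $b_j(x)\le1$. So its subgaussian norm is $O(\sqrt{N\log N})$, and $\E[(|\partial_t\Psi(x,t)|-K/4)_+]\le K/N^2$. Apply Proposition \ref{prop:ergodic} to this positive part, with threshold $K/4$, in both directions of time. It shows that (i) fails with probability at most $8/N^2$.

For (ii), every $j$-wave satisfies
\[
|\xi(y,t')-\xi(y',t')|\le2|f_j(y)-f_j(y')|+|\langle\gamma,f_j(y)-f_j(y')\rangle|.
\]
The waves are independent and symmetric, so $\Psi(y,t')-\Psi(y',t')$ has subgaussian norm $O(\sqrt{\log N})\cdot|f(y)-f(y')|$. Fix $1\le i\le V$, let $r:=R_i(x)$, and put
\[
\Theta(t'):=\max_{y\in\ball(x,3r)}|\Psi(y,t')-\Psi(x,t')|.
\]
For $k\in\mathbb Z$, let $t_k:=t+kr/N^2$ and $u_k:=10\sqrt{\log N}\,(1+|k|/N^2)$. By (G1) and Proposition \ref{prop:talagrand}, with probability at least $1-2e^{-u_k^2}$,
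\[
\Theta(t_k)=O\Big(r\sqrt{N\log N}\,\big(\log^{3/2}N+u_k\big)\Big)\le\frac K8\big(r+|t_k-t|\big),
\]
provided that $C_1$ is large enough. The failure probabilities sum to at most $N^{-3}$ over all $k$. Since $|\partial_t\Psi|=O(N\log N)$ everywhere, the function $\Theta$ is $N^2$-Lipschitz. Rounding $t'$ towards $t$ to a grid point, we get $\Theta(t')\le\frac K4(r+|t'-t|)$ for all $t'$. This gives (ii) for every $y$ with $d(x,y)/3<r\le4d(x,y)/3$. By a union bound over $i$, event (ii) fails with probability at most $N^{-2}$.
\end{proof}

\begin{claim}\label{cl:separate}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $x,y\in\X_j$ be $j$-active, and let $z=(x,t)$ and $z'=(y,t')$ satisfy $L_j/1000\le D(z,z')\le L_j$. Then a $j$-wave satisfies $\xi(z')-\xi(z)\ge c_0L_j/\alpha$ with probability at least $c_0$.
\end{claim}
\begin{proof}
We have $b_j(x)=b_j(y)=1$. The variable $\delta:=\alpha(\xi(z')-\xi(z))/L_j$ is symmetric, and $|\delta|\le2$. Averaging over $\vartheta$ and then over $\gamma$ gives
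\[
\E[\delta^2]=1-\cos\Big(\frac{t'-t}{L_j}\Big)\exp\Big(-\frac{\alpha^2|f_j(x)-f_j(y)|^2}{2L_j^2}\Big).
\]
Either $|t'-t|/L_j\in[1/2000,1]$, or $d(x,y)\ge L_j/2000$. In the latter case, separability, (G3) and $\alpha\le N$ give $|f_j(x)-f_j(y)|\ge L_j/(4\alpha)$. In both cases $\E[\delta^2]$ is at least a positive absolute constant. The claim follows since $\delta$ is bounded and symmetric.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tilt}]
Set $C_0:=30/c_0$ and $\lambda:=c_0/(60\alpha K)$. Then $1/\lambda=O(\alpha\sqrt N\log^2N)$, and $\lambda\le\lambda_0$ because $N\ge N_0$. If $f_j\equiv0$, then no point is $j$-active, and we take $\Phi_j:=\Phi$ and $G_j:=\emptyset$. For any other $j$, form a seed $\omega_j$ by appending a fresh $j$-wave $\xi$ to $\omega$ if $k_j<\bar k$, and by leaving $\omega$ unchanged otherwise. Let $\Phi_j$ be the tilt built from $\omega_j$.

For every $k$, we have $\prob(\min\{k_j+1,\bar k\}=k)\le2\,\prob(k_j=k)$. So the law of $\omega_j$ is at most twice that of $\omega$, which gives (T1). Since $|\xi|\le L_j/\alpha$, we have $|\Xi_j|\le L_j/(2\alpha K)=C_0\mu_j$, which is (T2).

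Let $G_j:=\emptyset$ if $k_j=\bar k$. Otherwise, let $G_j$ consist of the points $z=(x,t)$ such that $x$ is $j$-active, $x\in\X_j$, the point $z$ is exact for $\omega$, and
\[
\prob(z\text{ is not exact for }\omega_j\mid\omega)\le c_0/4.
\]
At a point that is exact for both seeds, $\Xi_j=\xi/(2K)$. So for $z,z'$ as in (T3), Claim \ref{cl:separate} shows that
\[
\Xi_j(z')-\Xi_j(z)\ge\frac{c_0L_j}{2\alpha K}=30\mu_j
\]
with conditional probability at least $c_0/2\ge1/C_0$. This is (T3).

Finally, fix $z=(x,t)$ with $x$ a $j$-active point of $\X_j$. We have $\prob(k_j=\bar k)\le1/N$. By Claim \ref{cl:exact}, $z$ fails to be exact for $\omega$ with probability at most $1/N$, and hence for $\omega_j$ with probability at most $2/N$. By Markov's inequality, $\prob(z\notin G_j)\le2/N+8/(c_0N)$. The point $x$ is $j$-active for $O(N)$ values of $j$, and lies outside $\X_j$ for at most $\beta$ values. So (T4) holds with $\beta+O(1)$.
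\end{proof}

\section{Conclusion}\label{sec:conclusion}
We have shown that a random tilt of the costs gives a sublogarithmic competitive ratio for MBPMD on every metric, and a nearly optimal one on doubling, minor-free and Euclidean metrics. We end with three questions.

\subsection{The exponent for general metrics}
The optimal exponent of $\log n$ lies between $1/2$ and $3/4$. Our loss comes from the scales of quick growth, where a tilt chosen without seeing the input separates points poorly. Can a tilt that is learned from the requests achieve the exponent $1/2$?

\subsection{Unknown metrics and deterministic algorithms}
Our tilt requires both randomness and knowledge of the metric. Is a ratio of $o(\log m)$ possible when the metric is revealed online? Can a deterministic algorithm achieve $O(\log^{1-\varepsilon}n)$ on all metrics?

\subsection{Poisson arrivals}
Our bounds hold for each input, so they also bound the ratio of expectations, in the sense of \cite{mari}, under any distribution on balanced inputs. It would be interesting to know whether Poisson arrivals allow a constant ratio for MBPMD, uniformly over all metrics and all input lengths.

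\end{document}
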